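\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
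\newcommand{\OO}{\mathscr O}
\newcommand{\FF}{\mathscr F}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lie}{Lie}

\title{$p$-curvature and invariant subvarieties of non-abelian cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bost/Ekedahl--Shepherd-Barron--Taylor conjecture for the isomonodromy foliation on every invariant subvariety of the moduli space of flat bundles on a smooth projective family. Thus a leaf is algebraic if and only if the $p$-curvature vanishes on its Zariski closure for almost all $p$. We prove the corresponding finiteness of monodromy for logarithmic connections with arbitrary complex exponents. Lam and Litt had treated the whole moduli space of a projective family, assuming that its components have integral points.

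The main step shows that vanishing $p$-curvature makes the isomonodromy equation linear. The linear equation is then compared with the Gauss--Manin connection of a family of spectral curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a smooth connected complex variety $S$, a point $s\in S$, and a smooth projective family $X\to S$ with connected fibers. The coarse moduli space $M_{\dR}(X/S,r)$ of flat bundles of rank $r$ on the fibers carries the isomonodromy foliation. Its monodromy is the action of $\Gamma=\pi_1(S,s)$ on the character variety $M_B(X_s,r)$. Lam and Litt \cite{LL26} showed that the $p$-curvature of this foliation constrains the action of $\Gamma$, as it does for Gauss--Manin connections by a theorem of Katz \cite{Kat72}.

Their hypothesis concerns all leaves at once, and it is seldom satisfied. For curves of genus at least two and $r\ge2$ it forces the family to be isotrivial \cite[Theorem 6.1.1]{LL26}. The aim of this paper is a criterion which applies to each leaf, whatever the behavior of the others, and which allows the fibers to be open.

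\subsection{Main results (applications)}
The guiding problem is the non-linear form of the Grothendieck--Katz conjecture.

\begin{conjecture}[Ekedahl--Shepherd-Barron--Taylor \cite{ESBT}, Bost \cite{Bos01}]\label{conj:esbt}
The leaves of an algebraic foliation are algebraic if and only if its $p$-curvature vanishes for almost all $p$.
\end{conjecture}

Lam and Litt work with the moduli stack of flat $\mathrm{SL}_r$-bundles on $X/S$.

\begin{theorem}[Lam--Litt {\cite[\S1.1]{LL26}}]\label{thm:LL}
Suppose that, for infinitely many $p$, the $p$-curvature of the isomonodromy foliation vanishes on this entire stack. Then $\Gamma$ acts through a finite group on the $\overline{\ZZ}$-points of the $\mathrm{SL}_r$-character variety. If every irreducible component has such a point, the same holds for the complex points, and all leaves are algebraic.
\end{theorem}

We call a closed subvariety of $M_{\dR}(X/S,r)$ \emph{invariant} if it is a union of leaves. Our first result is Conjecture \ref{conj:esbt} for all of these.

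\begin{thmx}\label{thm:A}
For an irreducible invariant subvariety $Z\subset M_{\dR}(X/S,r)$, the following are equivalent:
\begin{enumerate}
\item the $p$-curvature of the foliation induced on $Z$ vanishes for almost all $p$;
\item $\Gamma$ acts on $Z_s(\CC)$ through a finite group;
\item every leaf in $Z$ is algebraic.
\end{enumerate}
In particular, a leaf is algebraic if and only if the $p$-curvature vanishes on its Zariski closure for almost all $p$.
\end{thmx}

No integral points are required, and $Z_s$ need not be algebraic as a subset of the character variety.

To include open varieties, let $D\subset X$ be a relative simple normal crossings divisor and put $U=X\setminus D$. An \emph{isomonodromic family} consists of a smooth morphism $Z\to S$ with $Z$ connected, an algebraic foliation on $Z$ complementary to the fibers, and a logarithmic flat bundle on $(X_Z,D_Z)/Z$ whose monodromy character is locally constant along the leaves.

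\begin{thmx}\label{thm:B}
Suppose the foliation of an isomonodromic family has vanishing $p$-curvature for almost all $p$. Then a subgroup of finite index in $\Gamma$ fixes all the characters of $\pi_1(U_s)$ parametrized by $Z_s$.
\end{thmx}

The residues may have any complex eigenvalues and any Jordan form. For example, Theorem \ref{thm:B} applies to the Zariski closure of any solution of any Schlesinger system. For the whole moduli space, the case of semisimple residues with rational eigenvalues was anticipated in \cite[\S1.2]{LL26}.

\begin{remark}
Theorems \ref{thm:A} and \ref{thm:B} become false if ``almost all $p$'' is replaced by ``infinitely many $p$'' (Example \ref{ex:sharp}). For the whole moduli space infinitely many primes do suffice. As a by-product of the method, Corollary \ref{cor:whole} recovers Theorem \ref{thm:LL} without its assumption on integral points.
\end{remark}

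\subsection{The main structural result}
Both theorems rest on the following statement, whose precise form is Theorem \ref{thm:linear}.

\begin{thmx}[Linearization]\label{thm:C}
Let $Z$ be the normalization of an invariant subvariety of a moduli space of logarithmic connections on a family of curves, as in \S\ref{ss:setup}. Suppose its $p$-curvature vanishes for almost all $p$. Then, after shrinking $S$, there is a horizontal embedding $Z\hookrightarrow\PP(V)$, where $V$ is a flat bundle on $S$ with vanishing $p$-curvature. If the exponents are zero, the same holds with infinitely many $p$ in place of almost all.
\end{thmx}

The argument has three steps.

\emph{Step 1. (Geometry)} The isomonodromy vector field $v$ lifts to a connection $\nabla$ on the determinant line bundle $L$. Bott's vanishing theorem gives a relation between its $p$-curvature and those of the eigenbundles of the residues.

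\emph{Step 2. (Arithmetic)} The field $v$ has a pole along the boundary of Simpson's compactification. We must show that the poles of the derivatives $\nabla^n\sigma$ of a section of $L^m$ nevertheless stay bounded. For a linear equation of finite rank this kind of bound follows from a recurrence relation. Here the sections have finite rank over the Hitchin base, but the Hitchin map exists only on the boundary. Twisting by exponentials of the Hitchin coordinates gives a substitute, which is a finitely generated module over a Weyl algebra. In characteristic $p$ it exists only up to order $p$, and this precision is just enough.

\emph{Step 3. (Periods)} A one-parameter subgroup of the monodromy group of $V$ pushes points of $Z$ to the boundary, and so produces a family of spectral curves. Its tautological one-form lies in a subconnection of $H^1_{\dR}$ with vanishing $p$-curvature. The theorem of Katz and Andr\'e for such subconnections then shows that the subgroup is trivial.

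\subsection{Questions}
Our results concern semisimplified monodromy and regular singularities. We leave the following open.

\begin{question}
Does Conjecture \ref{conj:esbt} hold for invariant substacks of the de Rham stack, where extension classes are remembered? Does it hold for invariant subvarieties in the presence of irregular singularities?
\end{question}

Lam and Litt also conjecture that a leaf is algebraic as soon as its Taylor expansion is sufficiently integral \cite{LL25}. For isomonodromy they show that this would imply the full Grothendieck--Katz conjecture. We do not prove it.

\subsection{Related works}
The closest work is \cite{LL26}, which builds on theses of Papaioannou and Menzies. Leaves through Picard--Fuchs equations are treated in \cite{LL25}. The non-abelian Katz formula of \cite{LL26} was reproved by Barz \cite{Bar26}. Theorems \ref{thm:A}--\ref{thm:C} use neither that formula nor harmonic metrics, but they do use the observation in \cite[\S3.4]{LL26} that the polar part of $v$ is tangent to the Hitchin fibers. New invariant subvarieties have recently been conjectured by Lam \cite{Lam26}.

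The connection on $L$ is a form of the isomonodromic tau function \cite{JMU81}, and our construction follows Bott \cite{Bot70}. The $p$-curvature of $L$ on a fixed curve appears in \cite{BT16}. Step 2 is modeled on Katz's regularity theorem \cite{Kat70} and on the lattice argument of G\'erard and Levelt \cite{GL73}. Step 3 uses linear cases of the $p$-curvature conjecture due to Katz \cite{Kat72}, the Chudnovskys \cite{CC85}, Andr\'e \cite{And04} and Bost \cite{Bos01}.

\subsection{Outline}
Section \ref{sec:moduli} degenerates an invariant subvariety to the Dolbeault moduli space. Section \ref{sec:det} carries out Step 1. Section \ref{sec:growth} contains the central estimate, from which Section \ref{sec:linear} deduces Theorem \ref{thm:C}. Section \ref{sec:finite} proves Theorems \ref{thm:A} and \ref{thm:B} and discusses the set of primes.

\section{Invariant subvarieties and the Hodge filtration}\label{sec:moduli}
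This section fixes notation and proves two lemmas about poles at infinity.

\subsection{Reduction modulo $p$}\label{ss:modp}
We spread out algebraic objects over a finitely generated subring $R\subset\CC$, enlarged when necessary. A subscript $\pp$ denotes the fiber at a closed point of $\Spec R$, of residue characteristic $p$. A statement holds for \emph{general} $\pp$ if it holds on a dense open set.

The $p$-curvature of a foliation complementary to the fibers of $Z\to S$ vanishes at $\pp$ if the lifts $v$ of coordinate vector fields satisfy $v^p=0$ on $Z_\pp$. Vanishing for almost all $p$ means vanishing for general $\pp$. Vanishing for infinitely many $p$ means vanishing at all $\pp$ above infinitely many primes; such $\pp$ are Zariski dense. Both conditions are identities between derivations. They may therefore be checked on a dense open set, and they pass to invariant subvarieties, to generically finite covers, and to images under dominant horizontal maps.

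\subsection{The Hodge moduli space}
Until \S\ref{ss:proofs}, $S$ is an affine curve with an \'etale coordinate $u$ and function field $K$. The family $X\to S$ consists of curves of genus $g\geq2$, and $D=\sum D_i$ is a possibly empty union of disjoint sections. We freely shrink $S$ or replace it by a finite \'etale cover.

Let $M_{\Hod}\to S\times\Aff^1$ be the coarse moduli space of semistable logarithmic $\lambda$-connections of rank $r$ and degree zero. Its fibers at $\lambda=1$ and $\lambda=0$ are $M_{\dR}$ and $M_{\Dol}$, and $\Gm$ acts by scaling. We use four known facts.

\begin{enumerate}
\item[(M1)] $M_{\Hod}$ has an ample $\Gm$-linearized line bundle $L$. On the base of a family $E$, with projection $q$, it is a power of $\det Rq_*(E\otimes\epsilon)$. Here $\epsilon$ is a virtual bundle of non-zero rank, built from powers of $\omega_{X/S}$, with $\chi(E\otimes\epsilon)=0$. This is the polarization in the construction of \cite[I, \S4]{Sim94}, for $\OO(1)=\omega_{X/S}$.
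\item[(M2)] The Hitchin map $h$ from $M_{\Dol}$ to the Hitchin base is proper \cite{Nit91,Sim94}.
\item[(M3)] Every $\Gm$-orbit has a limit at $0$ \cite[\S5]{Lan14}, and $(M_{\Hod}\setminus h^{-1}(0))/\Gm$ is proper over $S$ \cite[\S11]{Sim97}. In particular, suppose an irreducible connection over $k((\tau))$, on a curve over an algebraically closed field $k\supset\CC$, has no limit in $M_{\dR}$. Then after a substitution $\tau=t^m$ there is $a>0$ such that $t^a\nabla$ extends over $k[[t]]$, with a non-nilpotent Higgs field at $t=0$.
\item[(M4)] Let $v$ be the isomonodromic lift of $\partial_u$ to $M_{\dR}\times\Gm\subset M_{\Hod}$, with $v(\lambda)=0$. Then $\lambda v$ is regular on $M_{\Hod}$, and on $M_{\Dol}$ it kills the functions pulled back by $h$ \cite[\S\S3.3--3.4]{LL26}.
\end{enumerate}
We recall why (M4) holds, also when $D\neq\emptyset$. Let $\kappa_{\alpha\beta}$ be the differences of local lifts of $\partial_u$ tangent to $D$. Regluing a $\lambda$-connection by $1+\varepsilon\nabla(\kappa_{\alpha\beta})$ deforms it functorially over the first-order deformation of the curve in the direction $\lambda\partial_u$. When $\lambda=0$ the regluing is by automorphisms of the Higgs bundle, so it preserves the characteristic polynomial.

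\subsection{The degeneration of an invariant subvariety}\label{ss:setup}
Fix a $\QQ$-subspace $\Lambda\subset\CC$ with $\CC=\QQ\oplus\Lambda$. Let $M\subset M_{\dR}$ be the locus where the residues have given characteristic polynomials, whose roots (the \emph{exponents}) lie in $\Lambda$. A connection with such exponents has degree in $\ZZ\cap\Lambda=0$. It is thus semistable, and it is stable exactly when it is irreducible. Deligne's canonical extension identifies the points of $M_s$ with the semisimple local systems having the corresponding local eigenvalues. Hence $M_s$ injects holomorphically into an affine variety and contains no complete curve, and the leaves in $M$ continue along every path in $S$.

Let $Z$ be the normalization of an irreducible closed invariant subvariety of $M$ whose general point is an irreducible connection. We assume that $Z_K$ is geometrically integral of positive dimension. Put $\lambda=t^\nu$, and let $Y$ be the normalization of the closure of the image of $Z\times\Gm$ in the pullback of $M_{\Hod}$ to the $t$-line. Thus $Y[1/t]=Z\times\Gm$. We take $\nu$ so divisible that $\{t=0\}$ is reduced, and write $Y_0$ for the scheme $\{\lambda=0\}$. Vector fields lift to normalizations in characteristic zero, so $v$ is regular on $Z$ and $\lambda v$ is regular on $Y$.

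We may assume that each component $\Delta$ of $Y_0$ dominates $S$. It defines an absolute value $|\cdot|_\Delta$ on $\CC(Y)$, trivial on $K$, with $|t|_\Delta=1/2$. Noether normalization of $h(Y_0)$ gives a proper surjection
\[
b=(b_1,\dots,b_d):Y_0\longrightarrow\Aff^d,\qquad (\lambda v)(b_i)=0.
\]
We call $\Delta$ \emph{large} if it dominates $\Aff^d$, that is, if $\dim h(\Delta)$ is maximal.

\subsection{Poles along large components}

\begin{lemma}\label{lem:finite}
For $m\ge0$ and $C>0$, the sections $\sigma\in H^0(Z_K,L^m)$ with $|\sigma|_\Delta\le C$ for all large $\Delta$ form a finite-dimensional $K$-vector space.
\end{lemma}

\begin{proof}
Work over $\overline K$. By (M3) there is a smooth projective variety $\overline Z$, say of dimension $n$, with a birational morphism to $(Y\setminus h^{-1}(0))/\Gm$. A power of $L$ descends to this quotient; taking powers of $\sigma$, we may assume that $L^m$ does. A power of $t$ cuts out a Cartier divisor $B$ on $\overline Z$, whose support is the complement of the preimage of $Z$. On each component $G$ of $B$, the bundle $\OO(B)$ is pulled back by $h$ from an ample bundle on the weighted projectivization of the Hitchin base. So $B$ is nef. Let $j(G)$ be the dimension of the image of $G$ there, and $j_0$ the largest of these numbers.

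It suffices to bound the pole of $\sigma$ along each $G$. If $j(G)=j_0$, only large components pass through the generic point of the center of $G$, and the bound follows from the normality of $Y$. We continue by descending induction on $j<j_0$. Fix an ample class $A$ and put
\[
\langle x,y\rangle=x\cdot y\cdot B^j\cdot A^{n-2-j}.
\]
By the Hodge index theorem this form has at most one positive eigenvalue. We have $\langle B,B\rangle>0$, since $j<j_0$. Components with $j(G)<j$ lie in the radical. Those with $j(G)=j$ satisfy $\langle G,B\rangle=0$ and $\langle G,A\rangle>0$. Hence there is $c>0$ with $\langle F,F\rangle\le-c\|F\|^2$ for all effective combinations $F$ of the latter.

Write the polar divisor of $\sigma$ as $F+F'+F''$, collecting the components with $j(G)$ equal to, greater than and less than $j$. By induction $F'$ is bounded. The zero divisor of $\sigma$ has no component in common with $F$, so
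\[
0\le\langle mL+F'+F,F\rangle\le C'\|F\|-c\|F\|^2.
\]
Thus $F$ is bounded.
\end{proof}

\begin{lemma}\label{lem:functions}
For $f\in\OO(Z_K)$ we have $\max|vf|_\Delta\le\max|f|_\Delta$, the maxima being over large $\Delta$. Consequently, for general $\pp$ and large $\Delta$, the value $|v^{p-1}f|_\Delta$ on $Y_\pp$ is bounded independently of $\pp$.
\end{lemma}

\begin{proof}
Let $Y_\eta$ be the generic fiber of $b$. It is proper over $\CC(b)$, so the functions on its reduced subscheme $\{t=0\}$ form an \'etale $\CC(b)$-algebra $A$. This algebra lifts to $\OO(Y_\eta)$, and filtering by powers of $t$ gives $\OO(Y_\eta)=A[t]/(t^\nu)$. The derivation $\lambda v$ kills $\CC(b)$ and $t$, hence all of $\OO(Y_\eta)$. If $t^cf$ is regular along the large components, it is regular near $Y_\eta$, and so $\lambda v(t^cf)$ is divisible by $\lambda$ there. This is the first assertion. With Lemma \ref{lem:finite}, it places $f$ in a finite-dimensional $v$-stable $K$-vector space. Spreading out a basis gives the second.
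\end{proof}

\section{The determinant line bundle}\label{sec:det}
Here we lift $v$ to $L$ and find a relation satisfied by the $p$-curvature of the lift.

\subsection{Connections along the leaves}
A \emph{connection along $v$} on a line bundle is an operator given in local trivializations by $\nabla=v+\alpha$.

\begin{proposition}\label{prop:bott}
There are line bundles $L_0=L,L_1,\dots,L_l$ on $Z$, connections $\nabla_j$ along $v$ on them, and $\QQ$-linearly independent numbers $e_0=1,e_1,\dots,e_l\in\CC$, with the following property. If $\nabla_j=v+\alpha_j$ in rational trivializations, then
\[
d\Big(\sum_j e_j\alpha_j\Big)=\Lie_v\beta
\]
for a rational one-form $\beta$ on $Z$. If all exponents vanish, then $l=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to a smooth space.} Let $C_i$ be the conjugacy classes of the residues at a general point of $Z$. The locus $M^\circ\subset M$ of irreducible connections with these classes is invariant. It is smooth over $S$, of relative dimension $(2g-2)r^2+2+\sum\dim C_i$. A point of its boundary is a sum of $m$ irreducible connections, with total residues in the closures of the $C_i$. If $m=1$, some class is smaller, so the dimension drops by at least $2$. If $m\ge2$, the same formula applied to the summands shows that it drops by at least $2(m-1)(2g-3)\geq2$. Hence connections along $v$ extend from $M^\circ$ to the normalization of its closure. Since $Z$ maps to this normalization, it suffices to define the $L_j$ on $M$ and the remaining data on $M^\circ$.

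\emph{Step 2. The bundles $L_j$.} Let $A_i$ be the residue along $D_i$, and $E_i^a$ its generalized eigenspace for the exponent $a$. Choose a basis $e_1,\dots,e_l$ of the group generated by the exponents, write $a=\sum n_j(a)e_j$, and put
\[
L_j=\bigotimes_{i,a}(\det E_i^a)^{n_j(a)}.
\]
The exponents of each irreducible summand of a connection add up to zero. So automorphisms of polystable objects act trivially on $L_j$, and $L_j$ descends to $M$.

Choose a section of $X/S$ disjoint from $D$, and let $T\to M^\circ$ be the $\mu_r$-gerbe obtained by trivializing the determinant along it. It has the same coherent cohomology and rational Chow groups as $M^\circ$. On the curve $q:X_T\to T$ there is a universal bundle $E$. Let $J\subset\Omega_T^\bullet$ be the differential ideal generated by the one-forms killing $v$, and $I=J\Omega^\bullet_{X_T}$. Isomonodromy gives $E$ a flat logarithmic connection along the rank two foliation defined by $I$, normalized so that the trivialization is horizontal. It induces connections $\nabla_j$ along $v$ for $j\ge1$.

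\emph{Step 3. A Chern class relation.} We claim that, for a universal sign,
\begin{equation}\label{eq:chern}
q_*\ch_2(E)=\pm\sum_{i,a}a\,c_1(E_i^a)\quad\text{in }H^2(T,\Omega^{\ge1}/J^2).
\end{equation}
Given local connections on $E$, the class $\ch_2(E)\in H^4(\Omega^{\ge2})$ is represented by the integrals over simplices of $\frac12\tr F^2$, where $F$ is the curvature of their affine combinations. Away from $D$, use connections extending the flat partial connection. Then $F$ has coefficients in $I$, and the cocycle lies in $I^2$, as in \cite{Bot70}. So the image of $\ch_2(E)$ in $H^4(\Omega^{\ge2}/I^2)$ lifts to a class with supports in $D$. The same argument shows that the lift is independent of the extensions. We may compute it on the formal neighborhood of $D$.

Let $z$ be a local equation of $D_i$ in $X$. No two exponents differ by a non-zero integer. So there is a canonical isomorphism $E\simeq(E|_{D_i})[[z]]$, under which the partial connection is the pullback of one on $E|_{D_i}$ plus $A_i\,dz/z$, with $A_i$ horizontal. Extend the partial connection on $E|_{D_i}$ locally to connections $\nabla'$ preserving the subbundles $\ker(A_i-a)^m$. Use $\nabla'$ on the formal neighborhood, and $\nabla'+A_i\,dz/z$ on the punctured one. If $x$ is the total weight of connections of the second kind in an affine combination, then
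\[
F=F'+dx\wedge A_i\frac{dz}z+x\,\nabla'A_i\wedge\frac{dz}z .
\]
Both $F'$ and $\nabla'A_i$ have coefficients in $I$. Modulo $I^2$ we obtain
\[
\tfrac12\tr F^2\equiv dx\wedge\frac{dz}z\wedge\tr(A_iF')
=dx\wedge\frac{dz}z\wedge\sum_a a\tr(F'|E_i^a).
\]
This is the cocycle of $\pm[D_i]\cup\sum_a a\,c_1(E_i^a)$. The trace map $Rq_*\Omega^\bullet_{X_T}\to\Omega_T^\bullet[-2]$ is $\Omega_T^\bullet$-linear, so it takes $I^2$ to $J^2$. This proves \eqref{eq:chern}.

\emph{Step 4. Conclusion.} By (M1) and Grothendieck--Riemann--Roch, $c_1(L)$ is a non-zero rational multiple of $q_*\ch_2(E)$ after shrinking $S$. The term involving $c_1(E)$ drops out, because its coefficient is a multiple of $c_1(\omega_{X/S})$ of degree zero. Rescale $e_1,\dots,e_l$ by a rational number. Then \eqref{eq:chern} says that $\sum_{j\ge0}e_jc_1(L_j)\in H^2(M^\circ,\Omega^{\ge1})$ comes from $H^2(J^2)$. It is therefore the class of a closed two-form $\Omega$ with $\iota_v\Omega=0$.

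In terms of transition functions $g_j$ of the $L_j$, this means that there are local one-forms $\beta$ with $d\beta=\pm\Omega$, whose differences are $\sum e_j\,d\log g_j$. So $\alpha_0=\beta(v)-\sum_{j\ge1}e_j\alpha_j$ defines a connection along $v$ on $L$. Finally $d(\beta(v))=\Lie_v\beta$, since $\iota_vd\beta=0$.
\end{proof}

\subsection{The $p$-curvature relation}
When $v^p=0$, Jacobson's formula gives
\begin{equation}\label{eq:jacobson}
(v+\alpha)^p=\alpha^p+v^{p-1}\alpha .
\end{equation}

\begin{corollary}\label{cor:relation}
For general $\pp$ at which $v^p=0$ on $Z$, the functions $\psi_j=\nabla_j^p$ satisfy $\sum e_j\psi_j\in\OO(Z_\pp)^p$.
\end{corollary}

\begin{proof}
By \eqref{eq:jacobson}, $d(\sum e_j\psi_j)=\Lie_v^{p}\beta=\Lie_{v^p}\beta=0$. The variety $Z_\pp$ is normal over a perfect field, so a function with zero differential is a $p$-th power.
\end{proof}

\section{Growth of derivatives at infinity}\label{sec:growth}
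We now show that the $p$-curvature of a connection along $v$ determines how fast its powers grow along a large component.

Let $\FF$ be a globally generated torsion-free coherent sheaf of rank one on $Y$, with $H^1(Y_0,\FF/\lambda)=0$. Let $\nabla$ be a connection along $v$ on $\FF[1/\lambda]$ such that $\lambda\nabla$ preserves $\FF$. As $b$ is proper, $H^0(Y_0,\FF/\lambda)$ is generated over $\CC[b]$ by finitely many elements, say $N$. All of this remains true on $Y_\pp$ for general $\pp$, with the same $N$. Fix a large component $\Delta$ and write $|\cdot|=|\cdot|_\Delta$.

\subsection{A module over the Weyl algebra}
The following construction applies over $k=\CC$ for any $m$, and over the residue field $k$ of a general $\pp$ for $m\le p$.

Choose lifts $b^\alpha$ of $b$ on affine open sets $U_\alpha\subset Y$ covering $Y_0$. Let $\xi=(\xi_1,\dots,\xi_d)$ be new variables. Let $\mathscr M_m$ consist of the families $x_\alpha\in(\FF/\lambda^m)(U_\alpha)[\xi]$ such that
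\[
x_\alpha=\exp\big(\xi\cdot(b^\beta-b^\alpha)\big)\,x_\beta .
\]
The exponential makes sense because $b^\beta-b^\alpha$ is divisible by $\lambda$. The operators
\[
\xi_i,\qquad \hat b_i=b_i^\alpha+\partial/\partial\xi_i,\qquad
\lambda\widetilde\nabla,\quad\text{where }\widetilde\nabla=\nabla+\xi\cdot v(b^\alpha),
\]
respect this gluing rule. The first two kinds generate an action of the Weyl algebra $\mathscr W=k\langle\xi,\hat b\rangle$, and $\widetilde\nabla$ commutes with $\mathscr W[\lambda]$. By (M4), the functions $v(b^\alpha)$ are regular.

By the vanishing of $H^1$, the maps $\mathscr M_{m+1}\to\mathscr M_m$ are surjective, with kernel $H^0(Y_0,\FF/\lambda)[\xi]$. This kernel is generated by $N$ elements over $\mathscr W$. Hence $\mathscr M_m$ is generated by $N$ elements over $\mathscr W[\lambda]$.

\begin{definition}
An \emph{expansion of precision $m$} of $\sigma\in H^0(Y,\FF)$ is an element $x\in\mathscr M_m$ with $x|_{\xi=0}=\sigma\bmod\lambda^m$.
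\end{definition}

Any expansion lifts to one of higher precision: lift it arbitrarily by one step, and correct its constant term.

Fix a chart $U_\alpha$ meeting $\Delta$, trivialize $\FF$ at the generic point of $\Delta$, and give $k(Y)[\xi]$ the Gauss norm. Given an expansion $x$, lift $x_\alpha$ to $y\in\OO_{Y,\Delta}[\xi]$ with constant term $\sigma$, and put $y_n=\widetilde\nabla^ny$. Then
\[
|y_n|\le|\lambda|^{-n},\qquad y_n|_{\xi=0}=\nabla^n\sigma,
\]
and $x$ determines $y_n$ modulo $\lambda^{m-n}$.

For $Q\in\mathscr W[\lambda]$ exactly divisible by $\lambda^c$, put $|Q|=|\lambda|^c$. Then
\begin{equation}\label{eq:mult}
|Qz|=|Q|\,|z|\qquad(z\in k(Y)[\xi]).
\end{equation}
Indeed, a non-zero element of $\mathscr W$ acts on the terms of top $\xi$-degree in $k(\Delta)[\xi]$ as multiplication by a non-zero polynomial in $\xi$ and $b$. The $b_i$ are algebraically independent in $k(\Delta)$, because $\Delta$ is large.

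Each non-zero $y_n$ has a leading form in $k(\Delta)[\xi][t^{\pm1}]$. Given $\rho>0$, order the pairs
\[
\big(\rho^n|y_n|,\ \xi\text{-degree of the leading form of }y_n\big)
\]
lexicographically, and suppose they attain a maximum. The \emph{$\rho$-leading sequence} $(c_n)$ is then defined as follows. If the maximum is attained at $n$, then $c_n$ is the part of top $\xi$-degree of the leading form of $y_n$. Otherwise $c_n=0$. We write $\mathsf T$ for the shift operator on sequences.

\subsection{The estimate in characteristic $p$}

\begin{lemma}\label{lem:key}
Let $\pp$ be general, with $p>N$ and $v^p=0$ on $Y_\pp$, and put $\psi=\nabla^p$. Let $y_n$ come from an expansion of $\sigma$ of precision $p$.
\begin{enumerate}
\item If $|\psi|\le|\lambda|^{-N}$, then $|y_n|\le|\lambda|^{-2N}$ for $n\le p$.
\item Suppose $|\psi|>|\lambda|^{-N}$ and $|\sigma|=1$. Then the leading form of $\psi$ is $\phi^p$, where $\phi\in k(\Delta)t^{-a}$ and $1\le a\le\nu$. The $|t|^a$-leading sequence $c$ exists, and $(\mathsf T-\phi)^Nc=0$.
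\end{enumerate}
\end{lemma}

\begin{proof}
Lift $x,(\lambda\widetilde\nabla)x,\dots,(\lambda\widetilde\nabla)^Nx$ to a free $\mathscr W[\lambda]$-module of rank $N$ mapping onto $\mathscr M_p$. The ring $\mathscr W[\lambda]$ is a Noetherian domain, so it has a skew field of fractions. The lifts therefore satisfy a non-trivial linear relation, with coefficients $P_0,\dots,P_N$. We may assume that not all $P_i$ are divisible by $\lambda$. Put $Q_i=\lambda^iP_i$. Applying $(\lambda\widetilde\nabla)^n$ to the relation in $\mathscr M_p$ gives
\begin{equation}\label{eq:rec}
\Big|\sum_{i=0}^NQ_iy_{n+i}\Big|\le|\lambda|^{p-n},\qquad \max_i|Q_i|\ge|\lambda|^N.
\end{equation}
By \eqref{eq:jacobson} and $v^p=0$, we also have
\begin{equation}\label{eq:period}
y_{n+p}=\big(\psi+(\xi\cdot v(b^\alpha))^p\big)y_n,\qquad|\xi\cdot v(b^\alpha)|\le1 .
\end{equation}
For $0<\rho\le1$ write $u_n=\rho^n|y_n|$ and $q=\max_i\rho^{-i}|Q_i|$, so that $q\ge|\lambda|^N$.

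(1) Take $\rho=|\lambda|^{N/p}$. By \eqref{eq:period}, $u_{n+p}\le u_n$. So $u_n$ first attains its maximum at some $n_0<p$. If $n_0<N$, then $u_{n_0}\le|\lambda|^{-N}$. Otherwise let $j$ be the largest index with $\rho^{-j}|Q_j|=q$, and take $n=n_0-j$ in \eqref{eq:rec}. By \eqref{eq:mult}, the $j$-th term is strictly larger than all others. For $i<j$ this follows from the choice of $n_0$, and for $i>j$ from the choice of $j$. Hence
\[
q\,u_{n_0}\le\rho^n|\lambda|^{p-n}\le1,
\]
and again $u_{n_0}\le|\lambda|^{-N}$. For $n\le p$ we get $|y_n|\le\rho^{-p}|\lambda|^{-N}=|\lambda|^{-2N}$.

(2) Take $\rho=|\psi|^{-1/p}$. Since $\lambda\nabla$ preserves $\FF$, we have $\rho\ge|\lambda|$. By \eqref{eq:period} the $\rho$-leading sequence exists, and $c_{n+p}=\bar\psi c_n$, where $\bar\psi$ is the leading form of $\psi$. Also $\max u_n\ge|\sigma|=1$. For $n<p$,
\[
\rho^n|\lambda|^{p-n}\le\rho^p<|\lambda|^N\le q\max_i u_i .
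\]
So the error in \eqref{eq:rec} does not affect leading forms. Take leading forms, and then the terms of top $\xi$-degree. This gives a non-trivial linear recurrence of order at most $N$ for $c$, with constant coefficients in the field $k(\Delta)(t,\xi)$. It holds for $n<p$, hence for all $n$.

The minimal polynomial of $c$ thus divides $\mathsf T^p-\bar\psi$ and has degree between $1$ and $N<p$. Therefore $\bar\psi=\phi^p$ in that field, and the minimal polynomial is a power of $\mathsf T-\phi$. Since $\bar\psi$ is a monomial in $t$ free of $\xi$, so is $\phi$, and $\rho=|t|^a$ with $1\le a\le\nu$.
\end{proof}

\subsection{Independence of $p$}

\begin{proposition}\label{prop:dichotomy}
Let $\Pi$ be a Zariski dense set of closed points at which $v^p=0$. Then one of the following holds.
\begin{enumerate}
\item For general $\pp\in\Pi$ we have $|\psi|\le|\lambda|^{-N}$. In characteristic zero, $\sup_n|\nabla^n\sigma|<\infty$ for all $\sigma\in H^0(Y,\FF)$.
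\item There is $\varphi\in\CC(Y)$ with $1<|\varphi|\le|\lambda|^{-1}$, such that $|\psi-\varphi^p|<|\varphi|^p$ for general $\pp\in\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Partition the general points of $\Pi$ into $\Pi_0$, where case (1) of Lemma \ref{lem:key} occurs, and $\Pi_a$ for $1\le a\le\nu$, where case (2) occurs with that value of $a$.

Given $\sigma$, choose compatible expansions of all precisions over $\Frac R$. They define a sequence $y_n$ in the completion of $\CC(Y)[\xi]$. An expansion of fixed precision reduces modulo general $\pp$, and its reduction lifts to precision $p$. So Lemma \ref{lem:key} applies to the reductions of any finite number of the $y_n$, taken to any fixed precision.

If $\Pi_0$ is dense, it follows that $|\nabla^n\sigma|\le|y_n|\le|\lambda|^{-2N}$ for all $n$.

Suppose $\Pi_a$ is dense, with $a\ge1$, and take $|\sigma|=1$. Modulo $\pp\in\Pi_a$, the leading sequence has a non-zero term among its first $N$. Hence the $|t|^a$-leading sequence $c$ exists in characteristic zero. Regard the entries of $(\mathsf T-\phi)^Nc$ as polynomials in the unknown $\phi$. Finitely many of them generate the ideal they span, and these have a common root modulo general $\pp\in\Pi_a$. So they have a common root $\phi$ in characteristic zero. It is unique since $c\ne0$. It therefore reduces to the element $\phi$ of Lemma \ref{lem:key} for general $\pp\in\Pi_a$. In particular $\phi$ is a non-zero element of $\CC(\Delta)t^{-a}$, infinitely many $c_n$ are non-zero, and
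\[
\limsup|y_n|^{1/n}=|t|^{-a}.
\]

The growth of this one sequence shows that only one of the sets $\Pi_0,\dots,\Pi_\nu$ is dense. If it is $\Pi_0$ we are in case (1). Otherwise any lift $\varphi$ of $\phi$ satisfies (2).
\end{proof}

\section{Linearization}\label{sec:linear}
In this section the relation of Corollary \ref{cor:relation} is used to remove the leading terms $\varphi$ one at a time.

\subsection{Separating the exponents}
The next lemma is needed only when some exponents are non-zero.

\begin{lemma}\label{lem:frob}
Let $R$ be a finitely generated domain of characteristic zero, and let $e_0,\dots,e_l\in R$ be linearly independent over $\QQ$. If $c_j\in R$ satisfy $\sum e_jc_j^p\equiv0$ modulo general $\pp$, then all $c_j$ vanish.
\end{lemma}

\begin{proof}
After enlarging $R$, we may assume that it is smooth over $\ZZ$, and that the algebraic closure $k_0$ of $\QQ$ in $\Frac R$ is Galois over $\QQ$. For almost all primes $\mathfrak q$ of $k_0$, the congruence then holds in the domain $R/\mathfrak q$. Write $e_j=\sum_i e_{ji}w_i$, with $e_{ji}\in k_0$ and the $w_i\in R$ linearly independent over $k_0$. Some generalized Wronskian of the $w_i$ is non-zero. So for almost all $\mathfrak q$ they are linearly independent over the $p$-th powers in $R/\mathfrak q$, and $\sum_je_{ji}c_j^p\equiv0$ for each $i$. Taking $p$-th roots gives
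\[
\sum_j\mathrm{Frob}_{\mathfrak q}^{-1}(e_{ji})\,c_j\equiv0\pmod{\mathfrak q}.
\]
By Chebotarev's theorem, $\sum_j\gamma(e_{ji})c_j=0$ for all $i$ and all $\gamma\in\mathrm{Gal}(k_0/\QQ)$. The solution space of these equations is defined over $\QQ$. It contains no non-zero rational vector, as the $e_j$ are independent. Hence it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{theorem}\label{thm:linear}
Let $Z$ be as in \S\ref{ss:setup}, and suppose $v^p=0$ on $Z_\pp$ for all $\pp$ in a set $\Pi$. Assume that $\Pi$ contains the general closed point, or that $\Pi$ is dense and all exponents vanish. After shrinking $S$, there are a flat bundle $V$ on $S$ and a horizontal locally closed embedding $Z\hookrightarrow\PP(V)$, with $Z_s$ spanning $\PP(V_s)$. The $p$-curvature of $V$ vanishes for general $\pp\in\Pi$.
\end{theorem}

\begin{proof}
Throughout, $\pp$ is a general point of $\Pi$. We start from Proposition \ref{prop:bott} and allow ourselves to replace $\nabla_j$ by $\nabla_j-f_j$, with $f_j\in\OO(Z)$. By Corollary \ref{cor:relation} and \eqref{eq:jacobson}, the $p$-curvatures of the modified connections satisfy
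\begin{equation}\label{eq:g}
\sum_je_j\psi_j+v^{p-1}f=g_\pp^p,\qquad f=\sum_je_jf_j,\quad g_\pp\in\OO(Z_\pp).
\end{equation}

\emph{Step 1. Lifting polar parts.} Suppose we are given, for each component $\Delta$ of $Y_0$, a number $r_\Delta>0$ and functions $\varphi_{j,\Delta}\in\CC(Y)$, such that
\[
\Big|g_\pp-\sum_je_j^{1/p}\varphi_{j,\Delta}\Big|_\Delta\le r_\Delta
\]
for all $\Delta$ and general $\pp\in\Pi$. We claim that there are $f_j'\in\OO(Z_K)$ with $|f'_j-\varphi_{j,\Delta}|_\Delta\le r_\Delta$ for all $j$ and $\Delta$.

Take $\overline Z$ and $B$ as in the proof of Lemma \ref{lem:finite}, but over $K$. Each application of $v$ or $\nabla_j$ raises pole orders along $B$ by a bounded amount. So $g_\pp$ has poles of order at most some $c$ independent of $\pp$. By generic base change, it lies in the reduction of the finite-dimensional space $F=H^0(\overline Z,\OO(cB))\subset\OO(Z_K)$.

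Consider the span of the image of $F$ and of the vectors $(\varphi_{j,\Delta})_\Delta$ in the $K$-vector space
\[
\bigoplus_\Delta\CC(Y)/\{x:|x|_\Delta\le r_\Delta\}.
\]
A basis of this span remains independent modulo general $\pp$. Let a linear form on it vanish on $F$, and take the values $c_j$ on those vectors. Then $\sum e_j^{1/p}c_j\equiv0$, that is, $\sum e_jc_j^p\equiv0$. All $c_j$ vanish: this is clear if $l=0$, and otherwise it is Lemma \ref{lem:frob} for the coordinate ring of a model of an open set of $S$. The claim follows.

\emph{Step 2. Reduction to simple poles.} Pull $L_j$ back to $Z\times\Gm$ and extend it to a reflexive sheaf $\FF_j$ on $Y$, with $\FF_0=L$. Write $\nabla_j=v+\alpha_{j,\Delta}$ in a generator at $\Delta$. As $\lambda v$ is regular, $|vx|_\Delta\le|\lambda|^{-1}|x|_\Delta$ for all $x$. So \eqref{eq:jacobson} and \eqref{eq:g} give
\[
\Big|g_\pp-\sum_je_j^{1/p}\alpha_{j,\Delta}\Big|_\Delta^p\le C|\lambda|^{-p},
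\]
with $C$ independent of $\pp$. The value group is discrete, so for large $p$ we may take $C=1$. By Step 1 we can modify the $\nabla_j$ so that $|\alpha_{j,\Delta}|_\Delta\le|\lambda|^{-1}$ for all $\Delta$. Then $\lambda\nabla_j$ preserves $\FF_j$. Whenever this is so, the same estimate gives $|g_\pp|_\Delta\le|\lambda|^{-1}$ for all $\Delta$.

\emph{Step 3. Removing leading terms.} Fix $m$ so large that $L^m$ is very ample and that Section \ref{sec:growth} applies to $L^m$ and to the $\FF_j\otimes L^m$ with $j\ge1$. This is possible by Serre vanishing. Their $p$-curvatures are $m\psi_0$ and $\psi_j+m\psi_0$.

Suppose case (2) of Proposition \ref{prop:dichotomy} occurs for one of these sheaves and some large $\Delta$. Let $|t|^{-a}$ be the largest value of $|\varphi|$ which arises, so $1\le a\le\nu$. Taking rational linear combinations, we find $\varphi_{j,\Delta}\in\CC(Y)$ for all $j$ and all large $\Delta$, with
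\[
|\varphi_{j,\Delta}|_\Delta\le|t|^{-a},\qquad|\psi_j-\varphi_{j,\Delta}^p|_\Delta<|t|^{-ap}.
\]
By Lemma \ref{lem:functions}, the term $v^{p-1}f$ in \eqref{eq:g} is bounded at large $\Delta$. So Step 1 applies with $r_\Delta=|t|^{1-a}$ for large $\Delta$, and with $\varphi_{j,\Delta}=0$ and $r_\Delta=|\lambda|^{-1}$ for the other components. Replace $\nabla_j$ by $\nabla_j-f'_j$. Then $\lambda\nabla_j$ still preserves $\FF_j$. The new $p$-curvature is $\psi_j-f_j'^p-v^{p-1}f_j'$. By Lemma \ref{lem:functions} again, its absolute value is less than $|t|^{-ap}$ at every large $\Delta$. Thus $a$ has decreased. After at most $\nu$ such steps only case (1) occurs.

\emph{Step 4. The bundle $V$.} Let $\nabla$ be the resulting connection on $L^m$. Any $\sigma\in H^0(Z,L^m)$ extends to $Y$ after multiplication by a power of $t$. So the $\nabla^n\sigma$ are bounded at all large components, and by Lemma \ref{lem:finite} they span a finite-dimensional $K$-vector space. Hence there is a finite-dimensional $\nabla$-stable space of sections which embeds $Z_K$. Let $V$ be its dual, spread out over $S$.

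On this space of sections $\nabla^p$ is multiplication by $m\psi_0$. This function is therefore algebraic over the function field of $S_\pp$, and so belongs to it, as $Z_K$ is geometrically integral. Thus $V$ has scalar $p$-curvature. Twist $V$ by a connection on $\OO_S$ so that its determinant becomes trivial. This does not change $\PP(V)$, and makes the $p$-curvature zero for $p>\operatorname{rank}V$.
\end{proof}

\section{Finiteness of non-abelian monodromy}\label{sec:finite}
It remains to show that $V$ has finite monodromy, and to reduce the main theorems to the case of curves.

\subsection{Two linear cases of the $p$-curvature conjecture}
Let $V$ be a flat bundle on a smooth connected complex variety, with vanishing $p$-curvature for almost all $p$. It has regular singularities \cite{Kat70}, so its differential Galois group is the Zariski closure of its monodromy.

\begin{theorem}[Katz, Chudnovsky--Chudnovsky, Andr\'e, Bost]\label{thm:known}
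The monodromy of $V$ is finite if either
\begin{enumerate}
\item it is commutative, or
\item $V$ is a subconnection of $H^1_{\dR}$ of an abelian scheme.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite{CC85,And04,Bos01}. For (2) we recall the argument, following \cite{Kat72,And04}. By \cite[\S\S4.2, 4.4]{Del71}, the local system $H^1(\QQ)$ is semisimple, and the center $\mathcal E$ of its endomorphism algebra acts on the abelian scheme up to isogeny. The isotypic components of $H^1_{\dR}$ are the eigenspaces $H_\chi$ for the homomorphisms $\chi:\mathcal E\to\CC$. If $H_\chi$ meets $V$, its $p$-curvature vanishes for almost all $p$.

Katz's formula \cite[Theorem 3.2]{Kat72} identifies the $p$-curvature of $H^1_{\dR}$, equivariantly for $\mathcal E$, with the Frobenius pullback of the Kodaira--Spencer map. So the latter vanishes modulo $\pp$ on $H_{\chi'}$, where $\mathrm{Frob}_\pp\circ\chi'=\chi$. By Chebotarev's theorem it vanishes in characteristic zero for every conjugate $\chi'$ of $\chi$. The sum of these $H_{\chi'}$ is then unitary and has an integral structure, so its monodromy is finite.
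\end{proof}

\subsection{Periods of spectral curves}
Let $k$ be algebraically closed of characteristic zero, and $C$ a smooth projective curve over $k$. Let $(E,\nabla)$ be a logarithmic connection on $C_{k((t))}$, with poles and exponents defined over $k$. Suppose $t^a\nabla$ extends over $k[[t]]$, where $a>0$, with Higgs field $\theta$ at $t=0$. Let $\Sigma\to C$ be a smooth connected finite cover splitting the characteristic polynomial of $\theta$, and $\eta$ an eigenvalue. The residues of $\theta$ are nilpotent, so $\eta$ is a \emph{holomorphic} one-form on $\Sigma$.

Fix a non-constant $x\in k(C)$, and extend derivations of $k((t))$ to the function field so that they kill $x$. We call $(E,\nabla)$ \emph{isomonodromic along} such a derivation $\delta$ if $\delta$ lifts to an operator $\nabla_\delta$ on the generic fiber of $E$ which commutes with $\nabla(\partial_x)$.

\begin{lemma}\label{lem:periods}
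Suppose $(E,\nabla)$ is isomonodromic along $\delta=\delta_0+c\,t\partial_t$, where $\delta_0$ is a derivation of $k$ and $c\in\QQ$. Then the Gauss--Manin connection on $H^1_{\dR}(\Sigma/k)$ satisfies $\nabla^{GM}_{\delta_0}[\eta]=ac\,[\eta]$.
\end{lemma}

\begin{proof}
Extend scalars to $k(\Sigma)((t))$. Modulo $t$, the operator $t^a\nabla(\partial_x)$ is the linear map $\theta(\partial_x)$. By successive approximation, as in the Levelt--Turrittin theorem, its generalized eigenspaces lift to a $\nabla$-stable decomposition of $E$, with no non-zero horizontal maps between distinct summands. Let $E_\eta$ be the summand for $\eta$, and $n$ its rank. The map $E_\eta\to E/E_\eta$ induced by $\nabla_\delta$ is linear and horizontal, hence zero.

So on $\det E_\eta$ we have commuting operators $\partial_x+\alpha$ and $\delta+\alpha'$, where $\alpha\,dx=nt^{-a}\eta+O(t^{1-a})$. They commute exactly when $\delta\alpha=\partial_x\alpha'$. The coefficient of $t^{-a}$ in this identity says that $\delta_0\eta-ac\,\eta$ is exact.
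\end{proof}

\subsection{Relative curves}

\begin{theorem}\label{thm:curves}
Let $Z$ be as in \S\ref{ss:setup}, with vanishing $p$-curvature for almost all $p$. Then $\Gamma$ acts on $Z_s$ through a finite group.
\end{theorem}

\begin{proof}
Embed $Z$ in $\PP(V)$ by Theorem \ref{thm:linear}. Let $H$ be the differential Galois group of $V$; after a finite cover of $S$ it is connected. By Theorem \ref{thm:known}(1) it has no non-trivial commutative quotient, so it is perfect. We suppose $H\ne1$ and derive a contradiction.

\emph{Step 1. A family of spectral curves.} The group $H$ contains a non-trivial image of $\mathrm{SL}_2$, hence a non-scalar cocharacter $\mu$. Leaves continue along all paths, so $\Gamma$ preserves the locally closed set $Z_s^\circ\subset\PP(V_s)$ of irreducible connections in $Z_s$. So does its Zariski closure $H$. As $Z_s^\circ$ is irreducible and spans $\PP(V_s)$, it contains a point $z$ not fixed by $\mu$.

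Let $P\to S$ be the Picard--Vessiot $H$-torsor of $V$, and write $v$ again for its horizontal vector field. Then $v$ commutes with the action of $\mathfrak h=\Lie H$, its field of constants in $\CC(P)$ is $\CC$, and $v^p=0$ for general $\pp$. Consider
\[
P\times\Gm\longrightarrow M,\qquad (g,\tau)\longmapsto g\mu(\tau)z .
\]
This map takes $v$ to the isomonodromy field. It kills $\zeta-\tau\partial_\tau$, where $\zeta\in\mathfrak h$ generates $\mu$. So the corresponding connection is isomonodromic along both derivations.

Let $k$ be an algebraic closure of $\CC(P)$. The fibers of $M$ contain no complete curves, so the non-constant map $\mathbb G_{m,k}\to M_k$ has no limit at one end. Inverting $\mu$ if necessary, this end is $\tau=0$. By (M3), with $\tau=t^m$, we obtain a curve $\Sigma/k$ and a holomorphic form $\eta\ne0$. By Lemma \ref{lem:periods},
\begin{equation}\label{eq:eta}
\nabla^{GM}_v[\eta]=0,\qquad\nabla^{GM}_\zeta[\eta]=-\frac am[\eta]\neq0 .
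\end{equation}

\emph{Step 2. A subconnection with vanishing $p$-curvature.} Let $W$ be the kernel of $\nabla^{GM}_v$ on $H^1_{\dR}(\Sigma/k)$. The constants of $v$ in $k$ are $\CC$, so $W\otimes_\CC k$ injects into $H^1_{\dR}(\Sigma/k)$. As $\mathfrak h$ commutes with $v$, the Gauss--Manin connection gives a representation $\varrho$ of $\mathfrak h$ on $W$. As $v$ and $\mathfrak h$ span the tangent bundle of $P$, the space $W\otimes k$ is a subconnection. We spread it out, together with $\Sigma$, over a connected variety \'etale over $P$.

Its $p$-curvature along $v$ vanishes for general $\pp$, since $v^p=0$ and a basis is killed by $\nabla^{GM}_v$. Along $\zeta'\in\mathfrak h$ the $p$-curvature is $\varrho(\zeta')^p-\varrho(\zeta'^{[p]})$. Since $\mathfrak h$ is perfect, $\varrho$ is the differential of an algebraic representation of a finite cover of $H$. So this too vanishes for general $\pp$.

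By Theorem \ref{thm:known}(2), applied to the Jacobian of $\Sigma$, the connection $W\otimes k$ has a basis of flat sections over $k$. These are killed by $\nabla_v^{GM}$, so they lie in $W$. Thus $\varrho=0$, contradicting \eqref{eq:eta}.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The characters define a holomorphic map from the universal cover of $Z$ to $M_B(U_s,r)$, and $\Gamma$ has countably many normal subgroups of finite index. By Baire's theorem and analytic continuation, it suffices to show that the character at a very general point has finite orbit. We may therefore make dominant \'etale base changes of $S$ and $Z$. By \S\ref{ss:modp}, the hypothesis on $p$-curvature survives each of the following reductions.

First restrict to a curve in $S$ whose fundamental group surjects onto $\Gamma$; such curves pass through the general point, and $p$-curvature commutes with base change. Next replace $X$ by a family of complete intersection curves transverse to $D$. By the Lefschetz theorem this induces an injection on character varieties. We may then assume that $D$ is a union of sections.

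The exponents are constant along leaves, because their exponentials are. Replacing $Z$ by a component of a general level set, we may assume they are constant. Choose $n$ such that $n$ times each exponent lies in $\ZZ+\Lambda$. Enlarge $D$, and pull back to a family of covers of genus at least two, \'etale outside $D$, whose ramification indices over $D$ are divisible by $n$. Restriction of characters to a subgroup of finite index has finite fibers, so this does not affect finiteness of orbits. Elementary modifications along $D$ now move the exponents into $\Lambda$.

Finally, take a Jordan--H\"older filtration at the geometric generic point of $Z$, and spread it out. A semisimple representation has finitely many summands up to isomorphism, so each graded piece is again an isomonodromic family. We may thus assume that the general member is irreducible.

The classifying map $Z\to M$ is horizontal. The closure of its image is therefore invariant, with vanishing $p$-curvature for almost all $p$. If its fibers are finite there is nothing to prove. Otherwise, after a finite cover of $S$, Theorem \ref{thm:curves} applies to its normalization.
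\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (1). Some variety \'etale over $Z$ carries a family of flat bundles inducing its map to $M_{\dR}(X/S,r)$, and this is an isomonodromic family. By Theorem \ref{thm:B}, a subgroup of finite index fixes a dense subset of a general fiber of $Z$, hence the whole fiber. Transport along leaves gives (2).

Assume (2). A semisimple local system with finite orbit extends to the total space after a dominant \'etale base change of $S$. The extension is algebraic by the Riemann--Hilbert correspondence, so the leaf is algebraic; see \cite[Theorem 7.7.3]{LL25} and its use in \cite[\S6.3]{LL26}. This gives (3).

Assume (3). Then the foliation is generically the kernel of the differential of a rational map. This persists modulo general $\pp$, and (1) follows.
\end{proof}

\subsection{The set of primes}

\begin{example}\label{ex:sharp}
Consider the smooth projective models of the curves $y^7=x(x-1)(x-u)$. One eigenspace $V\subset H^1_{\dR}$ of the covering group is of type $(1,0)$ and has infinite monodromy \cite{CD17}. The connections $(\OO,d+\omega)$, with $\omega\in V$, form an invariant subvariety $Z\simeq V$ of $M_{\dR}(X/S,1)$. The Kodaira--Spencer map vanishes on $V$. So by Katz's formula the $p$-curvature of $Z$ vanishes for all large $p\equiv1\pmod7$. Yet the general leaf in $Z$ is not algebraic.
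\end{example}

For the whole moduli space, Theorem \ref{thm:linear} combines with the energy argument of \cite{LL26} to exclude this behavior. We need a weak form of the WKB lower bound for monodromy.

\begin{lemma}\label{lem:wkb}
Let $C$ be a smooth projective complex curve of genus at least two. A map from $\Gm$ to the irreducible locus of $M_{\dR}(C,r)$, which is algebraic for both the de Rham and the Betti structure, is constant.
\end{lemma}

\begin{proof}
Otherwise (M3) gives connections $\nabla_t$ such that $\lambda\nabla_t$, with $\lambda=t^a$, tends to a non-nilpotent Higgs field $\theta$. They have flat frames $\Phi_t$ on the universal cover whose monodromy is meromorphic in $t$. Let $t\to0^+$, fix a Hermitian metric on the family of bundles, and let $\pi$ be the representation of $\mathrm{GL}_r$ of strictly dominant highest weight $(m_i)$.

The functions $u_t=\lambda\log\|\pi(\Phi_t)\|$ are uniformly Lipschitz. They are locally within $O(\lambda)$ of subharmonic functions, and each deck transformation changes them by $o(1)$. After subtracting constants, any limit is subharmonic on $C$. So they tend to $0$ locally uniformly.

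Fix a point $x_0$, a local coordinate, a holomorphic frame with its standard norm, and $\varepsilon>0$. On a small disc, $u_t-\varepsilon|x-x_0|$ attains its maximum at points $x_t\to x_0$. Cauchy's estimate on the disc of radius $\lambda/\varepsilon$ about $x_t$ gives $\|\lambda\,\partial_x\pi(\Phi_t)\|\le3\varepsilon\|\pi(\Phi_t)\|$ at $x_t$. By the Cartan decomposition, $\pi(\Phi_t)$ attains its norm on a vector whose image is a highest weight vector for some Borel subgroup. Let $t\to0$ and then $\varepsilon\to0$. We find that $\theta(x_0)$ kills such a vector. So $\sum m_i\eta_i=0$ for some ordering of its eigenvalues $\eta_i$. The weights $(m_i)$ are Zariski dense, so all $\eta_i$ vanish. Thus $\theta$ is nilpotent, a contradiction.
\end{proof}

\begin{corollary}\label{cor:whole}
Under the $p$-curvature hypothesis of Theorem \ref{thm:LL}, the group $\Gamma$ acts through a finite group on all complex points of the $\mathrm{SL}_r$-character variety.
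\end{corollary}

\begin{proof}
As above, let $S$ be a curve and restrict to a family $C/S$ of complete intersection curves of genus at least two. Direct sum maps between moduli spaces are finite. So each component of the moduli space of $X/S$ has a finite cover $W$ on which the general member splits into irreducible summands. Let $Z$ be the normalization of the closure of the image of $W$ under one summand. Its $p$-curvature vanishes for infinitely many $p$. The same construction can be made on the Betti side, so $Z_s$ is also an affine variety $Z_B$. After a finite cover of $S$, it suffices to show that $\Gamma$ acts on $Z_B$ through a finite group. We may assume $Z_B$ is irreducible of positive dimension.

By \cite[Theorem 4.2.3 and \S\S5.3--5.4]{LL26}, the energy $\mathsf E(\rho)$ of the equivariant harmonic map on $C_s$ is $\Gamma$-invariant on $W_s$. Translation lengths are bounded by multiples of $\sqrt{\mathsf E}$. Conversely, comparison with a piecewise geodesic equivariant map gives $\sqrt{\mathsf E(\rho)}=O(\log(2+\|\rho\|))$, where $\|\cdot\|$ is the norm in an affine embedding. So the $\Gamma$-translates of a regular function on $Z_B$ satisfy a common polynomial bound on the normalization of $W_s$. They therefore form a bounded subset of a finite-dimensional space. Thus the closure $G$ of the image of $\Gamma$ is a compact Lie group, and $G_\CC$ acts algebraically on $Z_B$.

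By Theorem \ref{thm:linear}, $\Gamma$ acts on $Z_s\subset\PP(V_s)$ by projective transformations. Testing on a general projective frame in $Z_s$ shows that the same holds for its limits in $G$. So the action of $G_\CC$ is algebraic for the de Rham structure too. By Lemma \ref{lem:wkb} every cocharacter of $G_\CC$ acts trivially, and hence $G$ is finite.
\end{proof}

\end{document}
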